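\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\bN}{\mathbf N}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sm}{\mathsf m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cZ}{\mathcal Z}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[Energy critical modified fractional KdV equation]{On the energy critical defocusing modified fractional Korteweg-de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing modified fractional Korteweg-de Vries equation with the energy critical dispersion $\alpha=1/2$. Klein, Saut and Wang conjectured, from numerical evidence, that smooth solutions of any size are global and disperse for all exponents down to this one. We prove their conjecture at this threshold.

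Every $H^s$ solution, $s>3/2$, is global and tends to zero uniformly. Its $L^{10}$ space-time norm is bounded in terms of the energy alone, and its Sobolev norms stay comparable to their initial values for all time. No smallness or localization is assumed.

We also obtain global solutions that conserve the energy for all data in the energy space.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the defocusing modified fractional Korteweg-de Vries (modified fKdV) equation
\begin{equation}\label{eq:main}
u_t-u^2u_x-|D|^\alpha\partial_xu=0,\qquad u(0,x)=u_0(x),
\end{equation}
for a real function $u$ on $\R\times\R$, where $|D|^\alpha$ has symbol $|\xi|^\alpha$. Smooth solutions conserve the $L^2$ norm and the energy
\[
E(u)=\int_\R\Big(\frac12\big||D|^{\alpha/2}u\big|^2+\frac1{12}u^4\Big)dx .
\]
The symmetry $u\mapsto\lambda^{\alpha/2}u(\lambda^{1+\alpha}t,\lambda x)$ preserves the energy exactly when $\alpha=1/2$.

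Klein, Saut and Wang \cite{KSW} asked how much dispersion is needed to prevent the shocks of the underlying conservation law. They proved that shocks persist when $-1\le\alpha<0$. For $\alpha>0$ their simulations suggest a transition at the energy critical exponent. They expect singularities below it, and from it on they expect the following \cite[Section 5.6]{KSW}.

\begin{conjecture}[\cite{KSW}]\label{conj}
If $\alpha\ge1/2$, smooth data of arbitrary mass give solutions of \eqref{eq:main} that are global and disperse.
\end{conjecture}

For $\alpha\ge1$ global existence follows from local well-posedness in the energy space. This is due to Kenig and Takaoka \cite{KT} for $\alpha=1$ and to Guo \cite{Guo} for $1<\alpha\le2$; see \cite{BCS} for rougher data. For $0<\alpha<1$ the equation is quasilinear. In that range Saut and Wang \cite{SW} proved global existence and modified scattering for small localized data. We know of no published global regularity result for large data and any $\alpha<1$.

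Our aim is to prove Conjecture \ref{conj} at its endpoint $\alpha=1/2$. The usual approach to an energy critical problem \cite{Bou,CKSTT} relies on scattering and on a stability theory at the critical regularity. Neither is available here. A cubic nonlinearity on the line is long range, so even small solutions do not scatter, and the classical local theory needs $H^{3/2+}$ while the energy controls only $H^{1/4}$.

We therefore never compare two solutions. The proof rests on one a priori inequality: if the mass above some frequency is small on the scale of that frequency, then very little mass can cross it, although the energy at higher frequencies may be large and concentrated. A finite induction on the energy then gives the result.

The plan is the following. Section \ref{s:main} contains the main theorem and its proof. Section \ref{s:energy} treats data in the energy space and ends with a comment on other values of $\alpha$.

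\section{The case $\alpha=1/2$}\label{s:main}

\subsection{Main result}

We use the classical local theory \cite{Saut,ABFS}. For $u_0\in H^s(\R)$ with $s>3/2$, equation \eqref{eq:main} has a unique maximal solution in $C_tH^s$. It depends continuously on $u_0$, conserves mass and energy, and can be continued as long as its $H^s$ norm stays bounded.

\begin{theorem}\label{th:main}
\textup{(Rough version)} When $\alpha=1/2$, all classical Sobolev solutions of \eqref{eq:main} are global and disperse.

\textup{(Precise version)} Let $\alpha=1/2$, $s>3/2$ and $u_0\in H^s(\R)$ with $E(u_0)\le E$. Then the solution of \eqref{eq:main} exists for all $t\in\R$, and
\begin{equation}\label{m1}
\int_\R\int_\R u^{10}\,dx\,dt\le C(E).
\end{equation}
For $0<\sigma\le s$ and all $t\in\R$,
\begin{equation}\label{m2}
C(E,\sigma)^{-1}\|u_0\|_{\dot H^\sigma}\le\|u(t)\|_{\dot H^\sigma}\le C(E,\sigma)\|u_0\|_{\dot H^\sigma}.
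\end{equation}
Finally,
\begin{equation}\label{m3}
\|u(t)\|_{L^\infty}+\|\partial_xu(t)\|_{L^\infty}\longrightarrow0\qquad\text{as }t\to\pm\infty .
\end{equation}
\end{theorem}

\begin{remark}
The norm in \eqref{m1} is scale invariant. By \eqref{m2} there is no cascade toward high or low frequencies, even in infinite time. The proof gives the frequency envelope bound \eqref{env}, which is stronger than \eqref{m2}.
\end{remark}

\begin{remark}
The closest earlier work is that of Ifrim and Tataru \cite{IT1,IT4} on cubic defocusing flows with small non-localized data. In \cite{IT4} they treat general dispersion relations, for semilinear equations with smallness at the critical regularity. From these papers we take the quartic corrections of density-flux identities, the division of symbols behind them, and the positive diagonal sextic term used in Lemma \ref{le:L6}. Interaction functionals on the line go back to \cite{PV}.

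Lemma \ref{le:tao} is a local form of Tao's observation \cite{Tao} that energy travels faster than mass. Versions of it were used for large data scattering, with higher powers and $\alpha\ge1$, in \cite{Dod,FLPV,KK,CLS}. Induction on energy is due to Bourgain \cite{Bou}. The idea of stopping a cascade by frequency localized Morawetz estimates and almost conservation of mass comes from \cite{CKSTT}.
\end{remark}

\subsection{Proof of Theorem \ref{th:main}}

Put $\Lambda=|D|^{1/2}$ and $\omega(\xi)=\xi|\xi|^{1/2}$. Writing the solution of \eqref{eq:main} as $\sqrt3\,u(t,-x)$, we reduce to
\begin{equation}\label{eq}
u_t+\partial_x(\Lambda u+u^3)=0 .
\end{equation}
Let $u\in C(I;H^s)$ solve \eqref{eq} on a compact interval $I$. Double integrals and norms $\|\cdot\|_p$ are taken over $I\times\R$. We fix $A\ge1$. Implicit constants may depend on $E$ and $A$, and never on $I$ or on other norms of $u$.

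The letters $K,L,N$ range over $2^{\mathbb Z/100}$, and we put $K^-=2^{-1/100}K$. Let $0\le\varphi\le1$ be even, smooth and supported in $2^{-1/100}\le|\xi|\le2^{1/100}$, with $\sum_N\varphi(\xi/N)=1$ for $\xi\neq0$. We write $u_N=P_Nu=\varphi(D/N)u$, and $u_{\ge N}$, $u_{<N}$ for the partial sums. The energy bound gives $\|u_N\|_\infty\lesssim N^{1/4}$.

\subsubsection{Local averages}
Choose an even function $\phi_0$ of integral $1$, with spectrum in $[-1,1]$, such that
\[
\phi_0\approx(1+|x|)^{-3/2},\qquad|\phi_0'|+|\Lambda\phi_0|\lesssim\phi_0 .
\]
One may convolve $(1+x^2)^{-3/4}$ with a nonnegative band-limited Schwartz function. Let $R\ge2^{20}$ be a large absolute constant, and set
\[
\phi=R^{-1}\phi_0(\cdot/R),\qquad\phi_K=K\phi(K\cdot),\qquad\av f_K=\phi_K*f .
\]
We abbreviate $\av f=\av f_1$ and $|f|_p=\av{|f|^p}^{1/p}$. These are functions of $(t,x)$. For $L\le N$,
\begin{equation}\label{W1}
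(L/N)\phi_N\lesssim\phi_L\lesssim(N/L)^{1/2}\phi_N,\qquad\phi_L*\phi_N\approx\phi_L .
\end{equation}

For a symbol $\sm(\xi,\xi')$, let $[\sm](f,g)$ be the average $\av\cdot$ of the bilinear operator with this symbol, and let $[\sm]_f=[\sm](f,f)$. Only total frequencies $\zeta=\xi+\xi'$ with $|\zeta|\le1/R$ contribute. The next two bounds hold for $1<p<\infty$, uniformly in $R$. First,
\begin{equation}\label{W2}
|\sm(D)f|_p\lesssim|f|_p\qquad\text{if }|\partial_\xi^i\sm|\lesssim(1+|\xi|)^{-i}.
\end{equation}
Indeed, the kernel is a compactly supported Calder\'on--Zygmund kernel plus a rapidly decreasing one, and $\phi(x+y)\lesssim(1+|y|)^{3/2}\phi(x)$. Second, if $f$ has spectrum in $|\xi|\ge1/2$ and $|\partial_\xi^i\partial_\zeta^j\sm|\lesssim|\xi|^{-i}$ there, for $|\zeta|\le1/10$, then
\begin{equation}\label{W3}
\big|[\sm](f,g)\big|+R\big|\partial_x[\sm](f,g)\big|\lesssim|f|_p|g|_{p'} .
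\end{equation}
To see this, write $\sm$ as a Fourier integral in $\zeta$, and use \eqref{W2} and $|\phi'|\lesssim\phi/R$.

We now define the quantities to be controlled. Let $c_0\le2^{-32}$ be a small absolute element of $2^{\mathbb Z/100}$, chosen after $R$. With $v=u_{\ge K}$, put
\begin{gather*}
\rho_K=\av{v^2}_K,\qquad p_K=\av{v^4}_K,\qquad e_K=\av{(\Lambda^{1/2}v)^2}_K+p_K,\\
d_K^2=\min_{\beta\in\R}\av{(\Lambda v-\beta v)^2}_K,\qquad
Q_K=\rho_K\big(d_K^2+\av{v^6}_K\big)+e_Kp_K,\\
\lambda_K^2=\sum_{L\le c_0K}L^{1/2}\av{u_L^2}_L,\qquad m_K(t)=K^{1/2}\|u_{\ge K}(t)\|_{L^2_x}^2 .
\end{gather*}
The minimum is taken separately at each $(t,x)$. Finally, let
\[
Z_K=\sup_Im_K+K^{1/2}\iint\big(Q_K+\lambda_K^2e_K\big),\qquad Z_K^*=\sup_{L\le K}(L/K)^AZ_L .
\]
We write $Z_K^*(I)$ when the interval matters. Scaling takes these quantities at level $K$ to the same quantities at level $1$, and preserves the energy. For $\sigma>0$,
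\begin{equation}\label{sob}
\sum_KK^{2\sigma-1/2}m_K\approx_\sigma\|u\|_{\dot H^\sigma}^2,\qquad\text{so that}\qquad\sum_Km_K(t)\lesssim1 .
\end{equation}
Since $u\in C(I;H^1)$, each $Z_K^*$ is finite, and
\begin{equation}\label{apriori}
Z_K^*\le C(u,I)K^{1/2}\qquad\text{for }K\le1 .
\end{equation}

The heart of the proof is the inequality
\begin{equation}\label{key}
Z_K\le\tfrac12Z_K^*+Cm_K(t)\qquad\text{for every }t\in I ,
\end{equation}
which we prove under the hypotheses of Proposition \ref{pr:key}. Until then we work at level $1$ and omit the index $1$ from $\rho,p,e,d,Q,\lambda,m,Z,Z^*$.

\subsubsection{Bounds implied by $Z^*$}
Let $v=u_{\ge1}$, $\ell=u_{<1}$ and $\tilde v=u_{\ge1/16}$. Set
\begin{gather*}
\tilde\rho=|\tilde v|_2^2,\qquad\tilde e=|\Lambda^{1/2}\tilde v|_2^2+\av{\tilde v^4},\qquad J=|\Lambda\tilde v|_2^2+\av{\tilde v^6},\qquad\Theta=\av{u^4},\\
\mu_N^2=\av{u_N^2}_{\min(N,1)},\qquad\tilde\lambda^2=\sum_{L\le2^{-10}}L^{1/2}\mu_L^2,\qquad J_N=|\Lambda u_{\ge2N}|_2^2+\av{\tilde v^6}.
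\end{gather*}
Then $\tilde\rho\lesssim\tilde e\lesssim J$ and $\tilde\rho^2\lesssim\Theta$. For $N\ge1/8$,
\begin{equation}\label{split}
N^{1/2}\mu_N^2\lesssim\tilde e,\qquad J\lesssim J_N+N\tilde\rho,\qquad\tilde e\lesssim J_N+N^{1/2}\tilde\rho .
\end{equation}
Let $\overline{f_N}$ be the convolution of $|f_N|$ with $N(1+N|x|)^{-100}$, and write $\bar u_N=\overline{u_N}$. By \eqref{W1} and H\"older's inequality,
\begin{gather}
|u_N|\lesssim\bar u_N\lesssim\min\big(N^{1/4},\max(1,N)^{1/2}\mu_N\big),\qquad|\bar u_N|_2\lesssim\mu_N,\label{pt1}\\
\bar u_L\lesssim L^{-1/8}\Theta^{1/4},\qquad\overline{P_L(u^3)}\lesssim L^{-3/8}\Theta^{3/4}\qquad(L\le8).\label{pt2}
\end{gather}
Summing the bound $\bar u_L\lesssim\min(L^{1/4},L^{-1/4}\tilde\lambda)$, and the same bound with $\lambda$, we get
\begin{equation}\label{pt3}
\sum_{L\le2^{-10}}\bar u_L\lesssim\tilde\lambda^{1/2},\qquad\sum_{L\le c_0}\bar u_L\lesssim\lambda^{1/2}.
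\end{equation}

\begin{lemma}\label{le:Z}
Let $\nu=1/(32A)$. Then $Z_K^*\lesssim_KZ^*$ for every $K$, and
\begin{gather}
\iint(\tilde\lambda^2+\Theta)\,\tilde e\lesssim Z^*,\qquad\iint\mu_N^2J_N\lesssim Z^*\quad(N\ge1/8),\label{Z1}\\
\|u_N\|_6^6\lesssim_NZ^*,\qquad\|P_N(u^3)\|_2^2\lesssim N^{1/2}Z^*\quad(N\ge1/4).\label{Z2}
\end{gather}
The bounds on $\|u_N\|_6$, on $\|P_N(u^3)\|_2$, and on $\iint\mu_N^2J_{N'}$ with $N'\ge\max(N,1/8)$, hold for every $N$ with constants depending on $N$. If $N\ge\max(3L/2,1/8)$, then
\begin{equation}\label{Z3}
\|\bar u_L\bar u_N\|_2\lesssim(Z^*)^{1/2}
\begin{cases}(LN)^{-1/4}\min\big(1,L^{-1/16}N^{-\nu}\big),&L\le8,\\ (L/N)^{1/2},&L>8.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{sep}
\av{u_L^2}_K\av{(\Lambda u_{\ge N})^2}_K\lesssim Q_K\qquad\text{if }L>K\text{ and }N\ge7L/5 .
\end{equation}
Take $K=1$, and let $\beta$ be the minimizer at the given point. If $\beta\le(6L/5)^{1/2}$, then \eqref{W2} gives $|\Lambda u_{\ge N}|_2\lesssim d$, while $|u_L|_2^2\lesssim\rho$. Otherwise \eqref{W2} gives $\beta|u_L|_2\lesssim d$, while $|\Lambda v|_2\le d+\beta\rho^{1/2}$. This proves \eqref{sep}.

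By definition $Z_K^*\le K^{-A}Z^*$ for $K\le1$. For $K>1$, \eqref{W1} and \eqref{W2} bound $m_K,Q_K,e_K$ by multiples of $m,Q,e$. The finitely many additional terms of $\lambda_K^2e_K$ are bounded by $Q_{c_0}$, thanks to \eqref{sep}. So $Z_K^*\lesssim_KZ^*$.

In the same way $\tilde\lambda^2\tilde e\lesssim\lambda_{1/16}^2e_{1/16}+Q_{c_0/16}$. By \eqref{pt3}, $\Theta\lesssim\tilde\lambda^2+p_{2^{-10}}$. This gives the first bound in \eqref{Z1}, and the second follows from \eqref{sep}. By \eqref{pt1}, $\|u_N\|_6^6\lesssim_N\iint\mu_N^2\av{u_N^4}\lesssim_N\iint Q_{N/2}$.

For $N\ge1/4$ we have $P_N(u^3)=P_N\big(u^3-(u-\tilde v)^3\big)$. The local Sobolev inequality gives $\|\tilde v\|_{L^4(x,x+1)}\lesssim\tilde e^{1/2}$. Hence, by Young's and H\"older's inequalities,
\begin{equation}\label{cube}
\|P_N(u^3)\|_2^2\lesssim N^{1/2}\iint\big\|u^3-(u-\tilde v)^3\big\|_{L^{4/3}(x,x+1)}^2\lesssim N^{1/2}\iint\tilde e\,\Theta .
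\end{equation}
The bounds for smaller $N$ follow by working at a lower level.

Finally, $\|\bar u_L\bar u_N\|_2^2\lesssim\max(1,L)\iint\mu_L^2\mu_N^2$ by \eqref{W1} and \eqref{pt1}. If $L\ge2^{-10}$, this integral is $O(N^{-1}Z^*)$ by \eqref{sep}. If $L<2^{-10}$, it is $O((LN)^{-1/2}Z^*)$ by \eqref{Z1}. It is also $O(N^{-1}L^{-A-1/2}Z^*)$, by \eqref{sep} at level $L/2$. Interpolating between these two bounds gives \eqref{Z3}.
\end{proof}

\subsubsection{Balance laws}
For frequencies $\xi,\xi'$ of opposite signs, write
\[
a=|\xi|^{1/2},\quad a'=|\xi'|^{1/2},\quad\sa=\frac{a+a'}2,\quad\Delta=\frac{a-a'}2=\frac{\zeta\,\mathrm{sgn}\,\xi}{4\sa}.
\]
Under the linear flow the density $[\sm]$ has flux $[\sm\sfc]$, where
\begin{equation}\label{c}
\sfc=\frac{\omega(\xi)+\omega(\xi')}{\xi+\xi'}=\frac32\sa+\frac{\Delta^2}{2\sa},\qquad\sa\sfc=\frac32aa'+2\Delta^2 .
\end{equation}

The first two laws concern the block $f=u_1$. With $V=(u_{\le1/64})^2$, we define $q_1$ and $q_2$ by
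\begin{align}
\partial_t\av{f^2}+\partial_x\big([\sfc]_f+3\av{Vf^2}\big)&=q_1,\label{B1}\\
\partial_t\av{f\Lambda f}+\partial_x\big([\sa\sfc]_f+3\av{Vf\Lambda f}\big)&=q_2.\label{B2}
\end{align}

The other two concern $v$. Put $Y=u^3-\ell^3$ and $F=(u^3)_{<1}-\ell^3$, so that
\[
v_t=-\partial_x(\Lambda v+Y-F),\qquad\ell_t=-\partial_x(\Lambda\ell+\ell^3+F).
\]
Let $\Gamma=[a'^2/(2a+2a')]$. Then $\frac12\av{v\Lambda w_x-w_x\Lambda v}=\partial_x\Gamma(v,w)$ and $\frac12\av{(\Lambda v)^2}+\Gamma(v,\Lambda v)=\frac12[\sa\sfc]_v$. By \eqref{W3},
\begin{equation}\label{Gam}
\Gamma(v,w)=\tfrac14\av{w\Lambda v}+O\big(R^{-1}|v|_4|w|_{4/3}\big).
\end{equation}
A direct computation gives
\begin{equation}\label{B3}
\partial_t\rho+\partial_xj=q_3,\qquad\partial_th+\partial_xg=q_4+q_6,
\end{equation}
where
\begin{align*}
j&=[\sfc]_v+\tfrac32p+\av{4\ell v^3+3\ell^2v^2},\\
h&=\tfrac12\av{v\Lambda v}+\tfrac14p+\av{\ell v^3+\tfrac32\ell^2v^2},\\
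g&=\tfrac12\av{(\Lambda v+Y)^2}+\Gamma(v,\Lambda v+Y-F),\\
q_3&=2\av{vF_x-\ell_x(v^3+3\ell v^2)},\qquad q_4=\av{F_x\Lambda v-(v^3+3\ell v^2)\Lambda\ell_x},\\
q_6&=3\av{\ell^2vF_x-\ell^2\ell_x(v^3+3\ell v^2)} .
\end{align*}
The term $q_6$ is harmless. The function $F$ is band-limited and each of its terms contains $\tilde v$, so $\|F_x\|_2^2\lesssim Z^*$ as in \eqref{cube}. Moreover $|\ell|+|\ell_x|\lesssim\Theta^{1/4}$ and $\|v\|_{L^4(x,x+1)}\lesssim\min(\Theta^{1/4},e^{1/2})$. Thus \eqref{Z1} gives
\begin{equation}\label{q6}
\|q_6\|_1\lesssim Z^* .
\end{equation}

The quartic sources share a common structure. Let $\bN=(N_1,\dots,N_4)$ with $N_1\le\dots\le N_4$, and let $\zeta=\xi_1+\dots+\xi_4$. A \emph{form of type $\bN$} is the average $\av\cdot$ of a quadrilinear operator whose symbol $t(\xi_1,\dots,\xi_4,\zeta)$ satisfies
\[
|\partial_{\xi_1}^{i_1}\cdots\partial_{\xi_4}^{i_4}\partial_\zeta^kt|\lesssim N_1^{-i_1}\cdots N_4^{-i_4}
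\]
near the supports of the $P_{N_i}$, for $|\zeta|\le1/10$. We denote any such form by $T_\bN$, and its arguments are $u_{N_1},\dots,u_{N_4}$ unless stated otherwise. Its kernel gives
\begin{equation}\label{ker}
|T_\bN|\lesssim\av{\bar u_{N_1}\bar u_{N_2}\bar u_{N_3}\bar u_{N_4}} .
\end{equation}

\begin{lemma}\label{le:adm}
Each of $q_1,\dots,q_4$ is a sum $\sum\gamma_\bN T_\bN$ of forms with odd symbols, over quadruples with $N_1\le8$, $N_3\ge1/4$ and $N_4\le4N_3$. Here $\gamma_\bN=N_2$ if $N_2\le8$, and $\gamma_\bN=N_1$ if $N_2>8$.
\end{lemma}

\begin{proof}
Expand every factor in frequency. Each term contains a factor with $N\ge1$, and the constraint $|\zeta|\le1/R$ then forces $N_3\ge1/4$ and $N_4\le4N_3$. The terms containing $\ell_x$ or $\Lambda\ell_x$ clearly have the stated form.

Each remaining term is the product of a factor of frequency between $1/2$ and $4$ and a multiplier applied to $u^3$ or $\ell^3$. This multiplier is a smooth function of $\zeta$ and of the frequency of the first factor. The claim is immediate if at most one factor of the cube has frequency $N\le1/64$. The terms with three such factors vanish.

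The terms with two such factors are commutators. For $F$ they add up to $3[P_{<1},V]u_{>1/64}$. For \eqref{B1} we write $\partial_xP_1(Vu_{>1/64})=Vf_x+[\partial_xP_1,V]u_{>1/64}$, and the first term produces the flux $3\av{Vf^2}$ and the source $3\av{V_xf^2}$. The law \eqref{B2} is treated in the same way. In all these cases the symbol has a factor $\xi_1+\xi_2=O(N_2)$.
\end{proof}

\subsubsection{Estimates on the quartic sources}
For $\delta>0$ we consider the amplitude condition
\begin{equation}\tag{$\mathrm A_K$}
\sum_{N\le K/\delta}\|u_N(t)\|_{L^\infty_x}\le\delta K^{1/4}\qquad\text{for all }t\in I .
\end{equation}
It puts no restriction on the frequencies above $K/\delta$. Let $H\ge H_0=2^{20}$ be a power of two, and let $X_H=\sum_{1/(4H)\le N\le4H}\|u_N\|_6^6$.

\begin{proposition}\label{pr:D}
Each $q\in\{q_1,\dots,q_4\}$ has a decomposition, depending only on $H$,
\[
q=\partial_tb+\partial_xr+S,\qquad b=b^0+b^1,\qquad r=r^0+r^1 .
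\]
Here $b^0$ and $r^0$ are averages of quartic forms in $u$ with smooth symbols. These symbols are supported where $1/(2H)\le|\xi_i|\le2H$ for all $i$ and $|\xi_i|\ge1/6$ for two values of $i$. If $\delta\le1/(4H)$ and $(\mathrm A_1)$ holds, then for every $M\in[4H,\infty]$,
\begin{gather}
|b|+|r|\lesssim_H\delta^{1/4}\Big(\sum_{1/8\le N\le M}N^{-3/8}\mu_N^2+M^{-3/8}\Theta^{1/2}\sup_{L\le8}L^{1/4}\mu_L\Big),\label{D1}\\
\iint\big(J|b^1|+\tilde e|r^1|\big)\lesssim\delta^{1/4}Z^*,\label{D2}\\
\|S\|_1\lesssim H^{-\nu/4}Z^*+C_HX_H^{1/4}(Z^*)^{3/4}.\label{D3}
\end{gather}
In particular $|b|+|r|\lesssim_H\delta^{1/4}\tilde\rho$ and $\|S\|_1\lesssim_HZ^*$.
\end{proposition}

\begin{proof}
Let $\Omega=\omega(\xi_1)+\dots+\omega(\xi_4)$. Under the linear flow, $\partial_t$ multiplies a symbol by $-i\Omega$, and $\partial_x$ multiplies it by $i\zeta$. The nonlinearity contributes the terms in which one argument $u_N$ is replaced by $-\partial_xP_N(u^3)$. We split the sum of Lemma \ref{le:adm} into three parts.

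\emph{Balanced terms: $N_1>1/H$ and $N_4\le H$.}
Let $q^0$ be the symbol of their sum, symmetrized and smoothly cut off to $|\zeta|<1/10$. It is odd and compactly supported away from the hyperplanes $\xi_i=0$. We claim that $q^0/\Omega$ is smooth on $\{\zeta=0\}$.

If three frequencies have the same sign, then $\Omega\ne0$, because $\omega$ is strictly superadditive on $(0,\infty)$. If $\xi_1,\xi_2>0>\xi_3,\xi_4$, put $y=\xi_1+\xi_3$ and $z=\xi_1+\xi_4$. Then
\[
\Omega=yz\int_0^1\!\!\int_0^1\omega''(\xi_1-\theta y-\theta'z)\,d\theta\,d\theta',
\]
and the integral is positive. Since $q^0$ is odd and symmetric, it vanishes when $y=0$ and when $z=0$. This proves the claim. Extending the quotient off $\{\zeta=0\}$ and cutting off, we find symmetric symbols with the stated support such that
\begin{equation}\label{div}
q^0=-i\Omega\,b^0+i\zeta\,r^0 .
\end{equation}
These forms satisfy \eqref{D1}, as we may put two factors in $L^\infty$. The sextic remainder has $L^1$ norm $\lesssim_HX_H^{1/2}(Z^*)^{1/2}$ by \eqref{Z2}.

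For all other quadruples, $N_1\le2^{-15}N_3$. Hence $\xi_2+\xi_3+\xi_4$ is much smaller than $N_3$, which forces $N_4\ge3N_2/2$. So \eqref{Z3} applies to both pairs $(N_1,N_3)$ and $(N_2,N_4)$. Put
\[
\theta=\min\big(H^{-1},(N_2/N_3)^2\big).
\]

\emph{Terms estimated directly: $N_2>8$, or $N_1>\theta$.}
These go into $S$, and we use $\|T_\bN\|_1\lesssim\|\bar u_{N_1}\bar u_{N_3}\|_2\|\bar u_{N_2}\bar u_{N_4}\|_2$.

If $N_2>8$, the contribution of $\bN$ is $\lesssim N_1^{3/4}N_3^{-1/4}(N_2/N_3)^{1/2}Z^*$. The sum over unbalanced quadruples is $O(H^{-1/4}Z^*)$.

If $N_2\le8$ and $N_1>\theta$, then necessarily $\theta=(N_2/N_3)^2\le1/H$. The sum over $N_1>\theta$ is
\[
\lesssim N_2\,(\theta N_3)^{-1/4}N_2^{-5/16}N_3^{-1/4-\nu}Z^*=N_2^{3/16}N_3^{-\nu}Z^* .
\]
Summing over $N_2/N_3\le H^{-1/2}$ gives $O(H^{-\nu/4}Z^*)$.

\emph{Terms with a very low frequency: $N_2\le8$ and $N_1\le\theta$.}
Let $\Omega'=\Omega-\omega(\xi_1)$ and $\Xi=\zeta-\xi_1$. There are symbols $\mathsf b,\mathsf r$ in $(\xi_2,\xi_3,\xi_4)$, obeying the bounds of type $\bN$, such that
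\[
N_2=N_3^{-1/2}\Omega'\,\mathsf b+\Xi\,\mathsf r .
\]
If $N_3\le100N_2$, this holds by homogeneity, since $\Omega'$ and $\Xi$ have no common zero with $\xi_2\xi_3\xi_4\ne0$. If $N_3>100N_2$ and $\xi_3\xi_4>0$, divide by $\Xi$. If $N_3>100N_2$ and $\xi_3\xi_4<0$, use
\[
\sfc(\xi_3,\xi_4)\,\Xi-\Omega'=\xi_2\big(\sfc(\xi_3,\xi_4)-|\xi_2|^{1/2}\big),
\]
whose right side has size $N_2N_3^{1/2}$. Consequently
\begin{equation}\label{NF}
N_2T_\bN=\partial_t\big(N_3^{-1/2}T'_\bN\big)+\partial_xT''_\bN+N_1T'''_\bN+N_3^{-1/2}\sum_{i=1}^4G_i ,
\end{equation}
where $G_i$ is $T'_\bN$ with $u_{N_i}$ replaced by $\partial_xP_{N_i}(u^3)$. We let $b^1$ and $r^1$ be the sums of $N_3^{-1/2}T'_\bN$ and $T''_\bN$, and we put the rest into $S$. Taking real parts, we may assume that all the forms are real.

By \eqref{Z3}, $\|N_1T'''_\bN\|_1\lesssim N_1^{3/4}N_2^{-1/4}N_3^{-1/2}Z^*$. By \eqref{pt2}, \eqref{split} and \eqref{Z1}, $\|N_3^{-1/2}G_1\|_1\lesssim N_1^{5/8}N_2^{-1/8}N_3^{-1}Z^*$. Both sum to $O(H^{-1/8}Z^*)$ over $N_1\le\theta$ and $N_2,N_3,N_4$.

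For $G_2,G_3,G_4$ we first sum over $N_1$, using $\sum_{N_1\le\theta}\bar u_{N_1}\lesssim\min(\theta^{1/4},\tilde\lambda^{1/2})$. Suppose that $N_2<1/H$ or $N_4>H$. Then $N_2/N_3\le32/H$, and $G_2$ contributes
\[
\lesssim N_2^{5/8}N_3^{-1}\iint\tilde\lambda^{1/2}\Theta^{3/4}\tilde e\lesssim N_2^{5/8}N_3^{-1}Z^* .
\]
By \eqref{Z2} and \eqref{Z3}, $G_3$ and $G_4$ contribute
\[
\lesssim N_3^{1/2}\theta^{1/4}\,N_2^{-5/16}N_3^{-1/4-\nu}\,N_3^{1/4}Z^*\le N_2^{3/16}N_3^{-\nu}Z^* .
\]
These bounds sum to $O(H^{-\nu/4}Z^*)$. Finitely many triples $(N_2,N_3,N_4)$ remain. For them, each $G_i$ with $i\ge2$ keeps two factors $u_{N},u_{N'}$ with $N'\ge1/4$, and it contributes
\[
\lesssim_H\|\tilde\lambda\bar u_{N'}\|_2^{1/2}\|\bar u_N^2\bar u_{N'}\|_2^{1/2}\|P_{N_i}(u^3)\|_2\lesssim_HX_H^{1/4}(Z^*)^{3/4}.
\]
This proves \eqref{D3}.

It remains to bound $b^1$ and $r^1$. We have $\sum_{N_1\le\theta}\bar u_{N_1}\lesssim\min(\delta,\theta^{1/4})\le\delta^{1/4}(N_2/N_3)^{3/8}$. So, with $\tau=\av{\bar u_{N_2}\bar u_{N_3}\bar u_{N_4}}$,
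\[
|b^1|\lesssim\delta^{1/4}\sum(N_2/N_3)^{3/8}N_3^{-1/2}\tau,\qquad|r^1|\lesssim\delta^{1/4}\sum(N_2/N_3)^{3/8}\tau .
\]
By H\"older's inequality, $\tau$ is bounded by a multiple of each of
\[
\mu_{N_3}\mu_{N_4},\qquad\mu_{N_2}\Theta^{1/2},\qquad\mu_{N_3}|\bar u_{N_2}\bar u_{N_4}|_2 .
\]
Using the first bound for $N_4\le M$ and the second for $N_4>M$ gives \eqref{D1}. By \eqref{split} and the first and third bounds,
\[
(N_3^{-1/2}J+\tilde e)\tau\lesssim\mu_{N_3}^2J_{N_3}+\mu_{N_4}^2J_{N_4}+N_3^{1/4}(\Theta\tilde e)^{1/2}|\bar u_{N_2}\bar u_{N_4}|_2 .
\]
The integral of the right side is $O(N_2^{-1/4}Z^*)$ by \eqref{Z1} and \eqref{Z3}. Since $\sum N_2^{1/8}N_3^{-3/8}<\infty$, we obtain \eqref{D2}.
\end{proof}

\subsubsection{Monotonicity}
Suppose that $\partial_t\rho_i+\partial_xj_i=S_i$ for $i=1,2$, with $j_i$ and $S_i$ integrable. Put $n_i=\sup_I\|\rho_i\|_{L^1_x}$. Differentiating $\int\!\!\int_{x<y}\rho_1(x)\rho_2(y)\,dx\,dy$ in time gives
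\begin{equation}\label{IM}
\Big|\iint(\rho_1j_2-j_1\rho_2)\Big|\le2n_1n_2+n_1\|S_2\|_1+n_2\|S_1\|_1 .
\end{equation}
The next lemma supplies the sign of the left side. It requires no smallness, and it fixes $R$.

\begin{lemma}\label{le:tao}
Let $R$ be large. Let $w\in H^s$ be real with spectrum in $|\xi|\ge1/2$, and define $\rho,p,e,d,Q$ from $w$ instead of $v$. With all brackets evaluated on $w$,
\begin{equation}\label{T1}
\int\big([1][\sa\sfc]-[\sfc][\sa]\big)\,dx\ge1.49\int\rho\,d^2\,dx .
\end{equation}
Moreover, let
\begin{gather*}
j^0=[\sfc]+\tfrac32p,\qquad h^0=\tfrac12[\sa]+\tfrac14p,\\
g^0=\tfrac12[\sa\sfc]+\av{w^3\Lambda w}+\tfrac12\av{w^6}+\Gamma(w,w^3).
\end{gather*}
Then $j^0\ge e$ and
\begin{equation}\label{T2}
\int(\rho g^0-j^0h^0)\,dx\gtrsim\int Q\,dx .
\end{equation}
\end{lemma}

\begin{proof}
In this proof the constants do not depend on $R$. The minimizer in $d$ is $\beta=[\sa]/\rho$, and $\rho d^2=[1][aa']-[\sa]^2$. Write $\{\sm\}=\partial_x[\sm]$. By \eqref{c}, the identity $\Delta^2=\zeta^2/(16\sa^2)$, and an integration by parts, the left side of \eqref{T1} equals
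\[
\frac32\int\rho d^2\,dx+\frac18\int\Big(\{1\}\{\sa^{-2}\}-\frac14\{\sa^{-3}\}\{\sa\}\Big)dx .
\]
We use the identity
\[
\frac12\Big(\frac1{y^2}+\frac1{z^2}\Big)-\frac18\Big(\frac z{y^3}+\frac y{z^3}\Big)=\frac3{4yz}-\frac{(y-z)^4}{8y^3z^3},
\]
where $y$ and $z$ stand for $\sa$ in the two brackets. The first term on the right gives the square $\frac34\{\sa^{-1}\}^2$. The second is a combination of terms $(y-z)^2y^{-i}z^{-k}$ with $i,k\ge1$. At a fixed point $x$ we write $y-z=(y-\beta)-(z-\beta)$, with $\beta$ frozen. This leaves the products
\[
\{(\sa-\beta)\sa^{-i}\}\{(\sa-\beta)\sa^{-k}\}\quad\text{and}\quad\{(\sa-\beta)^2\sa^{-i}\}\{\sa^{-k}\} .
\]
By \eqref{W3} the first is $O(R^{-1}\rho d^2)$. For the second, note that
\[
(\sa-\beta)^2=(a-\beta)(a'-\beta)+\Delta^2,\qquad2\Delta=(a-\beta)-(a'-\beta).
\]
So its first factor is $O(R^{-1}(d^2+\rho^{1/2}d))$. Its second factor equals $[4i\,\mathrm{sgn}(\xi)\Delta\,\sa^{1-k}]$, which is $O(\min(\rho,\rho^{1/2}d))$. The product is again $O(R^{-1}\rho d^2)$, and \eqref{T1} follows.

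By \eqref{W3} and \eqref{c}, both $[\sa]$ and $\frac23[\sfc]$ equal $|\Lambda^{1/2}w|_2^2+O(\rho/R)$. Also $\rho\lesssim|\Lambda^{1/2}w|_2^2$. This gives $j^0\ge e$. Now put
\[
y^2=\rho d^2,\qquad z^2=\rho\av{w^6}-p^2,\qquad\Pi=[\sa]p-\rho\av{w^3\Lambda w}.
\]
By \eqref{T1} and \eqref{Gam}, the left side of \eqref{T2} is at least the integral of
\[
0.745\,y^2+\tfrac12z^2-\tfrac54\Pi+\tfrac18[\sa]p+\tfrac18p^2-CR^{-1}\rho p .
\]
Apply the Cauchy--Schwarz inequality to the components of $\Lambda w$ and $w^3$ orthogonal to $w$ for the average $\av\cdot$. This gives $\Pi\le yz$. The pointwise inequality $w^3\Lambda w\ge\frac14\Lambda(w^4)$ of \cite{CC} and the bound $|\Lambda\phi|\lesssim R^{-1/2}\phi$ give $\Pi\le[\sa]p+CR^{-1/2}\rho p$. Hence
\[
\tfrac54\Pi\le1.15\,yz+0.1\,[\sa]p+CR^{-1/2}\rho p .
\]
Since $1.15^2<4\cdot0.745\cdot\frac12$ and $0.1<\frac18$, the integrand is $\gtrsim y^2+z^2+[\sa]p+p^2\approx Q$.
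\end{proof}

\subsubsection{Smallness of the $L^6$ norm of a block}

\begin{lemma}\label{le:L6}
Suppose that $\delta\le1/(4H_0)$, that $(\mathrm A_1)$ holds, and that $\sup_Im_{1/16}\le\delta$. Then $\|u_1\|_6^6\lesssim\delta^{1/4}Z^*$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{pr:D} with $H=H_0$ to \eqref{B1} and \eqref{B2}, and move $b$ and $r$ to the left sides. The corrected densities have $L^1_x$ norm $\lesssim\sup_Im_{1/16}\lesssim\min(\delta,Z^*)$. So the right side of \eqref{IM} is $O(\delta Z^*)$. We expand the left side.

The product of the quadratic terms is nonnegative by \eqref{T1}. The terms containing $b^1$ or $r^1$ are $O(\delta^{1/4}Z^*)$ by \eqref{D2}. The other quartic terms are $O(\min(\Theta,\delta^2\tilde\rho))$, so the product of two of them has integral $O(\delta^2Z^*)$.

The remaining products are sextic. We estimate them by freezing the frequency. Let $w=u_{\ge1/(8H_0)}$, and let $\beta$ and $d$ be defined from $w$ at the point under consideration. Put $k=\beta^2$. Let $\psi$ be the positive frequency part of $\sum_{1/(4H_0)\le N\le4H_0}u_N$. Then $|(\Lambda-\beta)\psi|_2\lesssim d$ and $\|\psi\|_\infty\lesssim\delta$. The terms with $V$ are
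\[
3\av{f^2}\av{Vf\Lambda f}-3\av{Vf^2}\av{f\Lambda f}.
\]
This expression is unchanged if $\Lambda$ is replaced by $\Lambda-\beta$. It is therefore $O(\delta\,d\,|f|_2^2\,\Theta^{1/2})$, and its integral is $O(\delta Z^*)$.

Next consider one of the remaining forms, of degree $n\in\{2,4\}$, with symbol $t$ cut off to $|\zeta|<1/10$. For each choice of signs, view $t$ as a compactly supported function of the variables $|\xi_i|^{1/2}$. Subtract its value at the point where they all equal $\beta$. That value vanishes unless there are as many plus as minus signs, because of the cutoff. The difference is a sum of smooth multiples of $|\xi_i|^{1/2}-\beta$. So the form equals
\[
\tbinom n{n/2}\,t(k)\,\av{|\psi|^n}+O\big(d\,|\psi|_{2n-2}^{n-1}\big),
\]
where $t(k)$ is the value of $t$ at $(k,-k)$ or $(k,k,-k,-k)$, and is zero if $\beta\le0$. In the product of a quadratic and a quartic form the error is $O(\delta\,d\,|\psi|_2^2|\psi|_4^2)=O(\delta\,Q_{1/(8H_0)})$.

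We now compute the frozen coefficient. Let $\sm$ be the symbol of one of the two densities as a form in $u$, so that $\sm(k)$ is $\sm_1=\varphi^2$ or $\sm_2=k^{1/2}\varphi^2$. Near $(k,k,-k,-k)$,
\[
q^0=-\frac i2\sum_{l=1}^4(\zeta-\xi_l)\,\sm(\xi_l,\zeta-\xi_l).
\]
Evaluate \eqref{div} at $(k,k,-k,-k)+\varepsilon(1,1,1,1)$ and differentiate at $\varepsilon=0$. This gives
\[
r^0(k)-\omega'(k)b^0(k)=-\tfrac12\big(3\sm(k)+k\sm'(k)\big).
\]
The frozen density is $2\sm\av{|\psi|^2}-6b^0\av{|\psi|^4}$, and the frozen flux is $2\sm\omega'\av{|\psi|^2}-6r^0\av{|\psi|^4}$. So the frozen sextic term is
\[
6k(\sm_1\sm_2'-\sm_2\sm_1')\av{|\psi|^2}\av{|\psi|^4}=3k^{1/2}\varphi(k)^4\av{|\psi|^2}\av{|\psi|^4}.
\]
This is at least one fifth of $12\varphi(k)^6\av{|\psi|^2}\av{|\psi|^4}$, which is the frozen value of $\av{f^2}\av{f^4}$. Hence $\iint\av{f^2}\av{f^4}\lesssim\delta^{1/4}Z^*$. The left side dominates $\|f\|_6^6$ by \eqref{pt1}.
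\end{proof}

\subsubsection{Proof of \eqref{key}}
By Bernstein's inequality, for every $\delta$ there are $\kappa\in2^{-\mathbb N}$ with $\kappa<1$, and $\eta>0$, such that
\begin{equation}\label{hyp}
\sup_Im_{\kappa K}\le\eta\ \Longrightarrow\ (\mathrm A_L)\text{ and }\sup_Im_L\le\delta\ \text{ for all }L\in[\delta K,K/\delta].
\end{equation}
Indeed, the frequencies below $\kappa K$ contribute $O(\kappa^{1/4}K^{1/4})$ to the amplitude, and the others are controlled by $m_{\kappa K}$.

We have two balance laws for the block density $\av{u_L^2}_L$. The first is uncorrected. Its flux is quadratic and its source is $-2\av{u_L\partial_xP_L(u^3)}_L$, which has $L^1$ norm $O(L|I|)$. The second is \eqref{B1}, corrected with $H=H_0$ and rescaled to level $L$. Call its source $S_L$. We define
\[
\fs_L(I)=\begin{cases}\min\big(L^{3/2}|I|,\,L^{1/2}\|S_L\|_1\big)&\text{if }(\mathrm A_L)\text{ holds},\\ L^{3/2}|I|&\text{otherwise}.\end{cases}
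\]
Thus $\fs_L\lesssim Z_L^*$ whenever $(\mathrm A_L)$ holds.

\begin{proposition}\label{pr:key}
There are $\delta$, $\kappa$, $\eta$ and $C$, depending only on $E$ and $A$ and satisfying \eqref{hyp}, such that \eqref{key} holds whenever
\begin{equation}\tag{$\mathrm H_K$}
\sup_Im_{\kappa K}\le\eta\qquad\text{and}\qquad\sum_{L<K}\fs_L(I)\le1 .
\end{equation}
\end{proposition}

\begin{proof}
Take $K=1$ and fix $t\in I$. We write $o(1)$ for quantities that tend to zero with $\delta$, uniformly in $u$ and $I$.

By \eqref{hyp}, Lemma \ref{le:L6} applies at every level $N\in[1/(4H),4H]$ once $\delta\le1/(64H)$. Hence $X_H\lesssim_H\delta^{1/4}Z^*$. For such $N$, \eqref{split} and Lemma \ref{le:Z} give
\[
\iint J\av{u_N^4}\lesssim_H\delta^2\iint\mu_N^2J_{4H}+\|\tilde\rho\|_3\|u_N\|_6^4\lesssim_H\delta^{1/6}Z^* .
\]
Let $H=H(\delta)$ tend to infinity slowly enough as $\delta\to0$. Then the decompositions of $q_3$ and $q_4$ satisfy
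\begin{equation}\label{small}
|b_i|+|r_i|=o(1)\tilde\rho,\qquad\iint\big(J|b_i|+\tilde e|r_i|\big)=o(1)Z^*,\qquad\|S_i\|_1=o(1)Z^* .
\end{equation}
The corrected laws \eqref{B3} have densities and fluxes
\[
\rho^\sharp=\rho-b_3,\quad j^\sharp=j-r_3,\quad h^\sharp=h-b_4,\quad g^\sharp=g-r_4 .
\]

\emph{Step 1: the mass.}
Integrating the law for $\rho^\sharp$ gives
\begin{equation}\label{S1}
\sup_Im+\sup_I\|\rho^\sharp\|_{L^1_x}\lesssim m(t)+o(1)Z^* .
\end{equation}

\emph{Step 2: low frequencies against high frequencies.}
For each $L\le c_0$ choose the block law that realizes $\fs_L$. Multiply it by $L^{1/2}$ and sum over $L$. We obtain a law with density $\rho^\flat$, flux $j^\flat$, and a source whose $L^1$ norm is $O(1)$.

We rescale \eqref{D1}, with $M=2^{-10}/L$, and use \eqref{W1}. The corrections at level $L$ then satisfy
\[
L^{1/2}|b_L|+|r_L|\lesssim\delta^{1/4}\Big(\sum_{L/8\le N\le2^{-10}}(L/N)^{3/8}N^{1/2}\mu_N^2+L^{1/8}\tilde\lambda\,\Theta^{1/2}\Big).
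\]
The quadratic flux is at most $C_0L^{1/2}\mu_L^2$ with an absolute constant $C_0$, and the flux containing $V$ is $O(\delta^2L^{1/2}\mu_L^2)$. Therefore
\[
|\rho^\flat-\lambda^2|=o(1)(\tilde\lambda^2+\Theta),\qquad|j^\flat|\le C_0c_0^{1/2}\lambda^2+o(1)(\tilde\lambda^2+\Theta).
\]
Taking $M=\infty$ instead shows that $\|\rho^\flat\|_{L^1_x}\lesssim\sum_NN^{1/2}\|u_N\|_{L^2_x}^2\lesssim1$.

By Lemma \ref{le:tao}, $j^\sharp\ge e-o(1)\tilde e$. Also $|\rho^\sharp|\le C_0e+o(1)\tilde e$ and $|j^\sharp|\lesssim\tilde e$. We fix $c_0$ so that $C_0^2c_0^{1/2}\le1/2$. Then
\[
\rho^\flat j^\sharp-j^\flat\rho^\sharp\ge\tfrac12\lambda^2e-o(1)(\tilde\lambda^2+\Theta)\tilde e .
\]
Now \eqref{IM}, \eqref{Z1} and \eqref{S1} give
\begin{equation}\label{S2}
\iint\lambda^2e\lesssim m(t)+o(1)Z^* .
\end{equation}
By \eqref{pt3}, $\av{u_{\le8}^4}\lesssim\lambda^2+\sum_{c_0<N\le8}\av{u_N^4}$. So $\iint e\av{u_{\le8}^4}$ obeys the bound \eqref{S2} as well. With $\Theta'=\av{u_{\le8}^4}^{1/4}\Theta^{3/4}$, it follows that
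\begin{equation}\label{S2b}
\iint e\,\Theta'\lesssim m(t)^{1/4}(Z^*)^{3/4}+o(1)Z^* .
\end{equation}

\emph{Step 3: high frequencies against themselves.}
We apply \eqref{IM} to $\rho^\sharp$ and $h^\sharp$. We have $\|h^\sharp\|_{L^1_x}\lesssim1$ and $\|\rho^\sharp\|_{L^1_x}\lesssim\delta$. By \eqref{q6}, \eqref{small} and \eqref{S1}, the right side is $\lesssim m(t)+o(1)Z^*$. In the notation of Lemma \ref{le:tao} with $w=v$,
\[
\rho^\sharp g^\sharp-j^\sharp h^\sharp=(\rho g^0-j^0h^0)+\rho(g^\sharp-g^0)-b_3g^\sharp-(j^\sharp-j^0)h^\sharp-j^0(h^\sharp-h^0).
\]
We must bound the last four terms. First,
\[
|j-j^0|+|h-h^0|\lesssim\min(e,\Theta'),\qquad|j^0|\lesssim e,\qquad|h^\sharp|\lesssim e+o(1)\tilde e .
\]
Next let $Y_1=3\ell v^2+3\ell^2v$, so that $|Y_1|_2^2\lesssim\delta^2\Theta$ and $|\av{vY_1}|\lesssim\Theta'$. Since $F$ is band-limited, $|\Gamma(v,F)|\lesssim\Theta'$. By \eqref{Gam},
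\[
g-g^0=\big\langle\big(\tfrac54\Lambda v+v^3+\tfrac12Y_1\big)Y_1\big\rangle+O(\Theta').
\]
In particular $|g^\sharp|\lesssim J+\Theta$. We write $\Lambda v=\beta v+(\Lambda-\beta)v$ and use $|\beta\rho|\lesssim e$, which gives
\[
\rho\,|g-g^0|\lesssim e\,\Theta'+\delta(Q+\rho\,\Theta).
\]
By \eqref{small} and \eqref{Z1}, the four terms have integral $\lesssim\iint e\,\Theta'+o(1)Z^*$. Hence \eqref{T2} and \eqref{S2b} give
\[
\iint Q\lesssim m(t)+m(t)^{1/4}(Z^*)^{3/4}+o(1)Z^* .
\]
Add \eqref{S1} and \eqref{S2}, apply Young's inequality, and fix $\delta$ small. This proves \eqref{key}.
\end{proof}

From now on $\delta,\kappa,\eta$ are fixed. Since $Z_K^*=\max\big(Z_K,(K^-/K)^AZ_{K^-}^*\big)$ is finite, $(\mathrm H_K)$ implies
\begin{equation}\label{rec}
Z_K^*\le\max\big(2Cm_K(t),\,(K^-/K)^AZ_{K^-}^*\big)\qquad\text{for every }t\in I .
\end{equation}
Without any hypothesis, Lemma \ref{le:Z} gives
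\begin{equation}\label{mono}
Z_K^*\lesssim Z_{K^-}^* .
\end{equation}

\subsubsection{Induction on the energy}

\begin{lemma}\label{le:sub}
Let $K_0\le\infty$ and $\sum_{K\le K_0}Z_K^*(I)\le\cZ$. Then $I$ is a union of $O_\cZ(1)$ intervals $I'$ such that $\sum_{L\le K_0}\fs_L(I')\le1/2$ and each $m_K$ with $K\le K_0$ varies by at most $\eta/2$ on $I'$.
\end{lemma}

\begin{proof}
Let $\delta'\le\delta$ be small, and let $(\mathrm A'_K)$ be the amplitude condition with $\delta'$. By \eqref{hyp} for $\delta'$, it holds on $I$ for all $K\le K_0$ except $n=O_\cZ(1)$ of them.

Let $K$ be exceptional, and let $\tau>0$ be small in terms of $n$. Call an interval \emph{short} for $K$ if its length is at most $\tau K^{-3/2}$. If $I$ is not short, cut it into the least number of equal short pieces. If $(\mathrm A'_K)$ fails at a time $t$, then $\|u_N(t)\|_{L^\infty_x}\gtrsim K^{1/4}$ for one of boundedly many $N\approx K$, with constants depending on $\delta'$. The equation gives $|\partial_tu_N|\lesssim N^{7/4}$ and $|\partial_xu_N|\lesssim N^{5/4}$. So the piece containing $t$ contributes a fixed amount to $N\|u_N\|_6^6$, which is $O(\cZ)$ by \eqref{Z2}. Only $O_\cZ(1)$ pieces are of this kind. Merging the others and taking the common refinement over the exceptional $K$, we obtain $O_\cZ(1)$ intervals. On each of them every $K\le K_0$ either satisfies $(\mathrm A'_K)$, or is exceptional and the interval is short for it.

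Levels of the second kind contribute at most $n\tau$ to $\sum\fs_L$. For them $m_K$ varies by $O(\tau)$, because $\|q_3\|_{L^1_x}\lesssim\|u\|_{L^4_x}^4$. For levels of the first kind we correct the laws of $\av{u_K^2}_K$ and $\rho_K$ with $H=H_0$. By Proposition \ref{pr:D}, the normalized $L^1$ norms of all their sources add up to $O(\cZ)$, and the correction to $m_K$ is $O(\delta'^{1/4})$. A further subdivision into $O_\cZ(1)$ intervals makes the sum of the sources as small as we need.
\end{proof}

\begin{proposition}\label{pr:ind}
On every compact interval of existence, $\sum_KZ_K^*\lesssim1$.
\end{proposition}

\begin{proof}
Let $\eta_1>0$ be a constant, chosen below. We say that $I$ has \emph{rank $n$ with bound $\cZ$} if, for some $K_0$,
\[
\sum_{K\le K_0}Z_K^*(I)\le\cZ\qquad\text{and}\qquad\sum_{K\le K_0}m_K(t)\ge n\eta_1\quad\text{for all }t\in I .
\]
By \eqref{apriori}, every $I$ has rank $0$ with bound $1$. By \eqref{sob}, ranks are bounded by a constant. We claim that an interval of rank $n$ with bound $\cZ$ is a union of $O_\cZ(1)$ intervals, each of which either satisfies $\sum_KZ_K^*=O_\cZ(1)$ or has rank $n+1$ with bound $O_\cZ(1)$. Since $Z_K^*$ is subadditive in the interval, this claim proves the proposition.

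Let $\eta_0\le\eta/2$ be a small constant. Put $K^0=K_0$. Given $K^i$, let $K^i_a=2K^i/\kappa$, and choose $K^{i+1}>K_a^i$ so large that
\[
(K_a^i/K^{i+1})^AZ_{K_a^i}^*(I)\le\eta_0^2 .
\]
By \eqref{mono}, the ratio $K^{i+1}/K_0$ and the sum $\sum_{K\le K^{i+1}}Z_K^*(I)$ can be bounded in terms of $i$ and $\cZ$. Let $i_0$ be an integer with $i_0\eta_0>\sup_t\sum_Km_K(t)$, depending only on $E$ and $\eta_0$. Apply Lemma \ref{le:sub} at the level $K^{i_0}$.

Let $I'$ be one of the resulting intervals, and let $t_0\in I'$. For some $i<i_0$,
\[
\sum_{K^i<K\le K^{i+1}}m_K(t_0)\le\eta_0 .
\]
Write $K_a=K_a^i$ and $K_g=K^{i+1}$. Then $m_K\le\eta$ on $I'$ for $K^i<K\le K_g$. So $(\mathrm H_K)$ holds on $I'$ for $K_a<K\le K_g$.

If $(\mathrm H_K)$ holds on $I'$ for all $K\in(K_a,K']$, we iterate \eqref{rec} and sum. This gives, for every $t\in I'$,
\begin{equation}\label{sum}
\sum_{K_g<K\le K'}Z_K^*(I')\le C_1\Big(\eta_0^2+\sum_{K_a<K\le K'}m_K(t)\Big),
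\end{equation}
where $C_1$ depends only on $E$ and $A$. Let $K_b>K_g$ be the first level with $\sum_{K_a<K\le K_b}m_K(t_0)>2\eta_0$, and let $K_b=\infty$ if there is none.

We show by induction that $(\mathrm H_K)$ holds for $K_a<K\le K_b$. Let $K_g<K\le K_b$, and assume that it holds at the levels in $(K_a,K^-]$. By \eqref{sum} with $t=t_0$,
\[
\sum_{K_g<L<K}Z_L^*(I')\le3C_1\eta_0 .
\]
The levels $L$ in this sum satisfy $(\mathrm A_L)$, so $\fs_L\lesssim Z_L^*$ for them. Both conditions in $(\mathrm H_K)$ follow if $\eta_0$ is small.

Thus \eqref{sum} holds with $K'=K_b$, and $\sum_{K\le K_b}Z_K^*(I')=O_\cZ(1)$. If $K_b=\infty$, we are done. Otherwise, for every $t\in I'$,
\[
\eta_0\le\sum_{K_g<K\le K_b}m_K(t_0)\le C_1\Big(\eta_0^2+\sum_{K_a<K\le K_b}m_K(t)\Big).
\]
For $\eta_0\le1/(2C_1)$, the last sum is at least $\eta_1=\eta_0/(2C_1)$. Since $K_a>K_0$, the interval $I'$ has rank $n+1$.
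\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:main}]
Put $m_K^*(t)=\sup_{L\le K}(L/K)^Am_L(t)$, so that $m_K^*\le Z_K^*$. By Proposition \ref{pr:ind} and Lemma \ref{le:sub} with $K_0=\infty$, any compact interval of existence is a union of $O(1)$ intervals $I'$ on which $(\mathrm H_K)$ fails for only $O(1)$ levels. We use \eqref{mono} at those levels and \eqref{rec} at the others. Starting from $K\to0$ with the help of \eqref{apriori}, we find $Z_K^*(I')\lesssim m_K^*(t)$ for all $t\in I'$. Passing from one interval to the next, we conclude that
\begin{equation}\label{env}
m_K^*(t)\lesssim m_K^*(t')\qquad\text{for all }K\text{ and all times }t,t'\text{ of existence}.
\end{equation}
Take $A=2\sigma+1$. Then \eqref{sob} also holds with $m_K^*$ in place of $m_K$, and \eqref{env} gives \eqref{m2}. With $\sigma=s$ and the conservation of mass, the $H^s$ norm stays bounded. So the solution is global.

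Let $G=\sum_NNu_N^6$. By \eqref{Z2}, scaling, and Proposition \ref{pr:ind}, $\int_\R\int_\R G\lesssim1$. Since $|u_N|\lesssim\min(N^{1/4},(G/N)^{1/6})$, summing over $N$ gives $|u|\lesssim G^{1/10}$. This proves \eqref{m1}.

Each $u_N$ lies in $L^6(\R^2)$ and is uniformly Lipschitz in $(t,x)$. Hence $\|u_N(t)\|_{L^\infty_x}\to0$ as $|t|\to\infty$, and the same holds for $\partial_xu_N$. The norm $\|u_N(t)\|_{W^{1,\infty}}$ is bounded by a multiple of $\min(N^{1/2},N^{3/2-s})$, uniformly in time. So \eqref{m3} follows by dominated convergence.
\end{proof}

\section{Variant: data in the energy space}\label{s:energy}

The constants in \eqref{m1} and \eqref{env} depend only on the energy. This allows us to pass to rough data without losing energy in the limit.

\begin{theorem}\label{th:energy}
Let $\alpha=1/2$ and $u_0\in H^{1/4}(\R)$. Then \eqref{eq:main} has a distributional solution
\[
u\in C(\R;H^{1/4}(\R))\cap L^{10}(\R^2)
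\]
that conserves mass and energy, satisfies \eqref{m1}, and obeys $\|u(t)\|_{L^4}\to0$ as $|t|\to\infty$.
\end{theorem}

\begin{proof}
We use the form \eqref{eq}. Let $u^n$ be the global solution with data $(u_0)_{\le2^n}$. The energies are bounded, so \eqref{env} with $A=1$ gives
\[
\sup_n\sup_tm_K[u^n](t)\lesssim m_K^*[u_0].
\]
The right side is summable in $K$. Thus the high frequency tails of $u^n$ are uniformly small in $H^{1/4}$.

Let $\chi$ be smooth, equal to $0$ near the origin and to $1$ near infinity. We have
\[
|\omega(\xi)-\omega(\xi')|\lesssim|\xi-\xi'|\big(|\xi\xi'|^{1/4}+|\xi-\xi'|^{1/2}\big).
\]
With the energy bound, this gives $\frac d{dt}\int\chi(x/r)(u^n)^2\,dx=O(1/r)$ for $r\ge1$. So the spatial tails are uniformly small on bounded time intervals.

Since $\partial_tu^n$ is bounded in $H^{-5/4}$, a subsequence converges in $C([-T,T];H^{1/4})$ for every $T$. The equation and the conservation laws pass to the limit, because $H^{1/4}\subset L^4$. So do \eqref{m1} and the bounds on $m_K$ and $\|u_N\|_6$. As before, $\|u_N(t)\|_{L^\infty_x}\to0$ for each $N$, and hence $\|u_N(t)\|_{L^4_x}\to0$. The low and high frequency tails are small in $L^4_x$, uniformly in time. The decay follows.
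\end{proof}

\begin{remark}
We do not prove uniqueness in the class of Theorem \ref{th:energy}, and we treat only $\alpha=1/2$. The argument uses throughout that the energy is the same at every level. For $\alpha<1/2$ the rescaled energy grows with the frequency, and the induction of Proposition \ref{pr:ind} has no reason to stop. Whether singularities form in that range, as conjectured in \cite{KSW}, is not decided here.
\end{remark}

\end{document}
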